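\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theointro}{Theorem}
\newtheorem{corointro}[theointro]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\tr}{tr}

\title{Lyapunov vectors at the boundary of spaces of representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated group with a finitely supported probability measure, and let $G$ be a reductive group over a local field. We show that the rescaled Lyapunov vector of a representation $\Gamma\to G$ extends continuously to Parreau's compactification of the space of representations. Its value at the boundary is the Lyapunov vector of the limit action on an affine building. This follows from a large deviation estimate for random matrix products whose constants depend only on the dimension and on the smallest weight. They do not depend on the field, and no irreducibility or proximality is assumed. The estimate also shows that, for finitely supported measures in any dimension, Lyapunov exponents are log-H\"older continuous, and that the top exponent is H\"older continuous wherever it is simple.
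\end{abstract}

\section{Introduction}

\paragraph{Spaces of representations.}
Let $\Gamma$ be an infinite finitely generated group and $G$ a reductive group over a local field, acting on its symmetric space or Bruhat--Tits building, as in \cite[\S2.2]{Par}. We fix a base point $x_0$, and write $\delta(x,y)$ for the distance with values in a closed Weyl chamber. Each $g\in G$ has a translation vector $v(g)$ in that chamber.

Parreau \cite{Par} compactifies the space of conjugacy classes of completely reducible representations $\Gamma\to G$ by means of the spectra $v\circ\rho$. A sequence $[\rho_k]$ that leaves every compact set tends to the boundary point $[w]$ if there are $t_k>0$ with
\begin{equation}\label{conv}
v(\rho_k(\gamma))/t_k\longrightarrow w(\gamma)\qquad\text{for every }\gamma\in\Gamma .
\end{equation}
She proves that $w$ is the spectrum of an action of $\Gamma$ on an affine building.

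The convergence \eqref{conv} concerns one element at a time. For the building to serve as a model of $\rho_k$, it should also describe elements whose length is arbitrarily large compared with $k$. The first case to understand is that of a typical element. Fix a finitely supported probability measure $\mu$ on $\Gamma$, and let $\gamma_n$ be a product of $n$ independent elements of law $\mu$. The \emph{Lyapunov vector} of $\rho$ is
\[
\Lambda(\rho)=\lim_{n\to\infty}\tfrac1n\,\E\,\delta(x_0,\rho(\gamma_n)x_0).
\]
For $G=\SL_d$ it is the list of Lyapunov exponents. The question is whether the limits in $n$ and in $k$ can be exchanged.

\paragraph{Some examples.}
If $\mu$ is the Dirac mass at $\gamma$, then $\Lambda(\rho)=v(\rho(\gamma))$. The exchange of limits is then the asymptotic continuity of $v$ \cite[\S4.2]{Par}, one of the main steps in Parreau's construction.

For $G=\SL_2(\mathbb C)$, Dujardin and Favre \cite{DF} proved it along meromorphic one-parameter families whose limit action is non-elementary, and in some elementary cases.

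Kifer's example \cite{Kif} shows what can go wrong. Take $\mathrm{diag}(e^t,e^{-t})$ with probability $1-p$ and a quarter turn with probability $p>0$. Products grow at rate about $t$ for a time of order $1/p$, but the Lyapunov exponent is $0$. For fixed $\mu$, one has to show that no long and rare word can play the part of the quarter turn.

\paragraph{Goal.}
We show that the limits can always be exchanged. Let $D(\rho)$ be the minimal displacement of $\rho$ for a fixed finite generating set \cite[\S5.5]{Par}. For a function $w$ from $\Gamma$ to the Weyl chamber, put $\Lambda_n(w)=\frac1n\E\,w(\gamma_n)$.

\begin{theointro}\label{T1}
There are $C,c>0$, depending on $\Gamma$, $G$ and $\mu$, such that the following holds.
\begin{enumerate}
\item For every $\rho:\Gamma\to G$ and every $n\ge1$,
\[
\|\Lambda(\rho)-\Lambda_n(v\circ\rho)\|\le C\,(1+D(\rho))\,n^{-c}.
\]
\item Let $[\rho_k]$ tend to a boundary point $[w]$, with $t_k$ as in \eqref{conv}. Then $\Lambda(w)=\lim_n\Lambda_n(w)$ exists and
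\[
\Lambda(\rho_k)/t_k\longrightarrow\Lambda(w).
\]
It is the Lyapunov vector of the limit action on the affine building.
\item In the same situation, for each $\varepsilon>0$ there are $c_\varepsilon>0$ and $k_0$ such that, for all $k\ge k_0$ and all $n$,
\[
\Prob\bigl(\|v(\rho_k(\gamma_n))/t_k-w(\gamma_n)\|>\varepsilon n\bigr)\le Ce^{-c_\varepsilon n}.
\]
\end{enumerate}
\end{theointro}

Thus convergence in the compactification is uniform on all but exponentially few elements of each length, counted with the law of the walk. Nothing is assumed about the limit action, which may fix a point at infinity or preserve a flat.

Theorem \ref{T1} comes from a statement about matrices. Let $K$ be any field with an absolute value. We use the sup norm on $K^d$ and the associated operator norm, and write $\spr$ for the spectral radius. Let $(A_s)_{s\in S}$ be a finite family in $\GL_d(K)$, and $(p_s)$ a probability vector with smallest weight $p>0$. Let $B_n$ be a product of $n$ independent factors, each equal to $A_s$ with probability $p_s$. The Lyapunov exponents are defined by $\lambda_1+\dots+\lambda_k=\lim\frac1n\E\log\|\wedge^kB_n\|$.

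\begin{theointro}\label{T2}
For every $d$ there is a constant $C$, depending only on $d$, with the following property. Suppose that $\|A_s^{\pm1}\|\le e^L$ for all $s$, where $L>0$, and $L\ge1$ if $K$ is archimedean. Then for all $0<\varepsilon\le1/2$ and $n\ge1$, the inequalities
\[
n\lambda_1-\varepsilon Ln\le\log\spr(B_n)\le\log\|B_n\|\le n\lambda_1+\varepsilon Ln
\]
hold with probability at least $1-C\exp(-(\varepsilon p)^Cn)$.
\end{theointro}

The theorem also has consequences away from the boundary. Fix $K$, $d$, $S$, $L\ge1$ and $p_0>0$. Let $\mathcal P$ be the set of data $(A_s,p_s)$ with $\|A_s^{\pm1}\|\le e^L$ and $p_s\ge p_0$, with the distance $\xi=\max_s\|A_s-A'_s\|+\sum_s|p_s-p_s'|$.

\begin{corointro}\label{C3}
\begin{enumerate}
\item On $\mathcal P$ one has $|\lambda_k-\lambda_k'|\le C(\log 1/\xi)^{-c}$ for all $k$ and all $\xi\le1/2$. The exponent $c>0$ depends only on $d$.
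\item For every $g>0$, the function $\lambda_1$ is H\"older continuous on the part of $\mathcal P$ where $\lambda_1-\lambda_2\ge g$.
\end{enumerate}
\end{corointro}

Continuity of $\lambda_1$ at quasi-irreducible points is due to Furstenberg and Kifer \cite{FK} and to Hennion \cite{Hen}. Le Page \cite{LP1,LP2} proved large deviation estimates and H\"older continuity under strong irreducibility and proximality, with constants that depend on these properties. Continuity without hypotheses was proved by Bocker and Viana \cite{BV} for $d=2$, and by Avila, Eskin and Viana \cite{AEV} for all $d$, without a modulus. For $d=2$, Tall and Viana \cite{TV} obtained pointwise H\"older and log-H\"older estimates, and Duarte and Klein \cite{DK2} obtained locally uniform subexponential large deviation estimates and weak H\"older continuity. The gap hypothesis in Corollary \ref{C3}(2) cannot be removed \cite{DKS}. The law of large numbers for the spectral radius of a fixed random product is due to Aoun and Sert \cite{AS}.

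To our knowledge, inequalities that are uniform over all matrices were known for the joint spectral radius \cite{Boc} and for moments of fixed positive order \cite{Mor}, but not for the Lyapunov exponent. We treat finitely supported measures only. For these, Corollary \ref{C3} gives an independent and quantitative proof of the theorem of \cite{AEV}; that paper also covers compactly supported measures.

\paragraph{On the structure of the proof.}
The obstacle is an almost invariant subspace on which the growth is too slow. Our first step removes it by a change of basis. In Section \ref{s-norms} we find a basis in which the matrices remain bounded and \emph{every} vector has the largest possible growth in $\theta$-th moment, for a small $\theta>0$. This is an analytic counterpart of Ribet's lemma \cite{Rib}, which selects an invariant lattice whose reduction has a prescribed submodule.

Suppose then that some vector grows slowly on average. In Section \ref{s-sub} we show that an almost stationary measure charges a finite, almost invariant family of subspaces, and is spread out inside each of them. This is a quantitative form of an argument of Furstenberg \cite{Fur}. In Section \ref{s-exp} we apply this to a measure carried by slow vectors. Induction on the dimension shows that typical growth on these subspaces is close to growth in moment, which is maximal by the first step. This proves Theorem \ref{T2}. Theorem \ref{T1} and Corollary \ref{C3} are deduced in Sections \ref{s-comp} and \ref{s-mod}.

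\section{Preliminaries}

This section contains the linear algebra we need and the definition of cocycles over finite sets, which are required by the induction. In Sections 2 to 5, the letter $C$ denotes constants that depend only on $d$ and may change from line to line.

\subsection{Norms and subspaces}

Norms and spectral radii do not change when $K$ is enlarged. We may therefore assume that $K$ is complete and algebraically closed, with $|K^*|=\mathbb R_{>0}$.

\paragraph{Cartan decomposition.}
Every $h\in\GL_d(K)$ can be written $h=kak'$, with $a$ diagonal and $\|k^{\pm1}\|,\|k'^{\pm1}\|\le d$. Here $k$ and $k'$ are unitary, or invertible over the valuation ring. In particular, for $1\le j<d$,
\begin{equation}\label{rankone}
\wedge^jh=P+E,\qquad \operatorname{rank}P=1,\qquad \|E\|\le C\,\frac{\|\wedge^{j-1}h\|\,\|\wedge^{j+1}h\|}{\|\wedge^jh\|}.
\end{equation}

\paragraph{Subspaces.}
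Let $W\subset K^d$ have dimension $k$. Choosing a maximal minor, we write $W$ as the image of a map $\iota:K^k\to K^d$ whose entries have modulus at most $1$, and which has a coordinate projection $\mathrm{pr}$ as a left inverse. Then $\|y\|\le\|\iota y\|\le d\|y\|$. The projection $\pi_W=\iota\circ\mathrm{pr}$ satisfies
\begin{equation}\label{proj}
\dist(v,W)\le\|v-\pi_Wv\|\le(d+1)\dist(v,W).
\end{equation}
We put $\sin(W,W')=\sup\{\dist(w,W'):w\in W,\ \|w\|=1\}$.

\begin{lemm}\label{hyper}
Let $T$ be an endomorphism of $K^d$ that does not vanish on $W$. There is a hyperplane $W''$ of $W$ such that, for all $v\in K^d$,
\[
\dist(v,W'')\le3\,\frac{\|Tv\|+\|T\|\dist(v,W)}{\|T|_W\|}.
\]
\end{lemm}

\begin{proof}
Choose a unit vector $w_0\in W$ and a coordinate $\varphi$ of $T$ with $|\varphi(w_0)|\ge\|T|_W\|/2$. Let $W''=W\cap\ker\varphi$. For $w\in W$, the vector $w-\varphi(w)w_0/\varphi(w_0)$ lies in $W''$, at distance at most $2\|Tw\|/\|T|_W\|$ from $w$. Now use $\|Tw\|\le\|Tv\|+\|T\|\|v-w\|$ and minimize over $w$.
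\end{proof}

\paragraph{$\theta$-norms.}
For $0<\theta\le1$, a \emph{$\theta$-norm} is a norm on $K^d$ relative to the absolute value $|\cdot|^\theta$.

\begin{lemm}\label{auer}
For every $\theta$-norm $N$ there is $h\in\GL_d(K)$ with $\frac12\|hv\|^\theta\le N(v)\le d\,\|hv\|^\theta$ for all $v$.
\end{lemm}

\begin{proof}
Since $K$ is complete, $N$ is equivalent to $\|\cdot\|^\theta$. So $|\det|$ is bounded on $d$-tuples of vectors with $N=1$. Choose such a tuple attaining half of the supremum, and let $hv$ be the coordinates of $v$ in this basis. The first inequality is Cramer's rule and the second is subadditivity.
\end{proof}

\subsection{Cocycles and their exponents}

We fix $S$ and $(p_s)$, with smallest weight $p$. A \emph{cocycle} of dimension $d$ with $M$ states consists of a set $X$ with $M$ elements, a transitive action on $X$ of the free group on $S$, and matrices $A(s,x)\in\GL_d(K)$. It is \emph{$b$-bounded} if $\|A(s,x)^{\pm1}\|\le e^b$ for all $s$ and $x$. It is \emph{reducible} if there are proper nonzero subspaces $W_x$ with $A(s,x)W_x=W_{sx}$. A \emph{conjugate} of $A$ is a cocycle $h_{sx}A(s,x)h_x^{-1}$.

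Let $s_1,s_2,\dots$ be independent with law $(p_s)$, and put
\[
B_n^x=A(s_n,s_{n-1}\cdots s_1x)\cdots A(s_2,s_1x)A(s_1,x).
\]
We write $B_n$ when $x$ is also random, with the uniform law. The \emph{exponents} of $A$ are
\[
\lambda(0)=\inf_n\frac1n\E\log\|B_n\|,\qquad
\lambda(\theta)=\liminf_n\frac1{n\theta}\log\E\|B_n\|^\theta\quad(\theta\ne0).
\]
The first infimum is a limit, by subadditivity. The function $\lambda$ is nondecreasing, by Jensen's inequality, and is invariant under conjugation. For $\theta>0$, submultiplicativity gives
\begin{equation}\label{inf}
\lambda(\theta)=\inf_n\frac1{n\theta}\log\max_x\E\|B_n^x\|^\theta ,
\end{equation}
and this infimum is again a limit.

\paragraph{Rescaling.}
For $b\ge1$, and for every $b>0$ if $K$ is ultrametric, $|\cdot|^{1/b}$ is an absolute value. A $b$-bounded cocycle is $1$-bounded for it, with exponents $\lambda(\theta/b)/b$. In particular it suffices to prove Theorem \ref{T2} for $L=1$.

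\paragraph{Growth of vectors.}
Let $Z=X\times\mathbb P(K^d)$. A letter $s$ acts on $Z$ by $(x,[v])\mapsto(sx,[A(s,x)v])$. Let $Q$ be the corresponding Markov operator. For $z=(x,[v])$ put
\[
f_m(z)=\E\log\frac{\|B^x_mv\|}{\|v\|}.
\]
Then $f_{m+1}=f_1+Qf_m$. If $A$ is $b$-bounded, it follows that
\begin{equation}\label{harm}
|f_m|\le bm,\qquad|f_m-Qf_m|\le2b .
\end{equation}

\begin{lemm}\label{hoef}
If $A$ is $b$-bounded, then for all $\theta>0$ and $m\ge1$,
\[
\lambda(\theta)\le\frac1m\max_x\E\log\|B_m^x\|+\theta b^2m,\qquad
\lambda(-\theta)\ge\frac1m\inf_Zf_m-\theta b^2m .
\]
\end{lemm}

\begin{proof}
If $|Y|\le bm$, Hoeffding's lemma gives $\log\E e^{\pm\theta Y}\le\pm\theta\,\E Y+\theta^2b^2m^2$. For the first inequality, take $Y=\log\|B^x_m\|$ and use \eqref{inf}. For the second, take $Y=\log(\|B^x_mv\|/\|v\|)$ and iterate with the Markov property.
\end{proof}

\section{Adapted norms}\label{s-norms}

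In this section we conjugate an irreducible cocycle so that all vectors have maximal growth in moment, while the matrices remain bounded.

\subsection{Shortening a change of basis}

\begin{lemm}\label{compress}
Let $(h_x)_{x\in X}$ be $M$ elements of $\GL_d(K)$, and let $H\ge0$. There are $g_x\in\GL_d(K)$ with $\|g_x^{\pm1}\|\le d\,e^{MdH}$ such that, for all $x,y$ and every matrix $B$,
\[
\|g_yBg_x^{-1}\|\le d^3\max\bigl(\|h_yBh_x^{-1}\|,\ e^{-H}\|B\|\bigr).
\]
\end{lemm}

\begin{proof}
Write $h_x=k_xa_xk_x'$, and let $e^{t_{x,i}}$ be the moduli of the diagonal entries of $a_x$. Define $\psi$ on the finite set $\{t_{x,i}\}$ as follows: it vanishes at the smallest value, and increases by $\min(t'-t,H)$ between consecutive values $t<t'$. Then $0\le\psi\le MdH$, and for all values $t\le t'$,
\[
\min(t'-t,H)\le\psi(t')-\psi(t)\le t'-t .
\]
Put $g_x=a'_xk'_x$, where $a'_x$ is diagonal with entries of modulus $e^{\psi(t_{x,i})}$.

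Let $\alpha$ be the $(i,j)$ entry of $k'_yBk_x'^{-1}$, and write $t=t_{y,i}$, $t'=t_{x,j}$. Then $|\alpha|\le d^2\|B\|$ and $|\alpha|e^{t-t'}\le d^2\|h_yBh_x^{-1}\|$. The corresponding entry of $g_yBg_x^{-1}$ has modulus $|\alpha|e^{\psi(t)-\psi(t')}$. In both cases $t\le t'$ and $t\ge t'$, we have $\psi(t)-\psi(t')\le\max(t-t',-H)$.
\end{proof}

\subsection{A basis in which every vector grows}

For $0<\theta\le1$ and $q>e^{\theta\lambda(\theta)}$, the series
\[
N_q(x,v)=\sum_{n\ge0}q^{-n}\,\E\|B_n^xv\|^\theta
\]
converges and defines a $\theta$-norm for each $x$. It satisfies
\begin{equation}\label{resolvent}
\sum_sp_s\,N_q(sx,A(s,x)v)=q\bigl(N_q(x,v)-\|v\|^\theta\bigr).
\end{equation}
Limits of these norms are extremal norms in the sense of Barabanov and Protasov \cite{Bar,Pro}; see also \cite{GL}. The point of the next statement is that its constants are uniform.

\begin{prop}\label{adapted}
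Let $A$ be irreducible and $1$-bounded, with $M$ states, and let $0<\theta\le1$. Put $b=1+3\log d$. Then $A$ has a $b$-bounded conjugate for which
\begin{equation}\label{moment}
\E\|B_n^xv\|^\theta\ge e^{-CM^2\log(2/p)}\,e^{n\theta\lambda(\theta)}\,\|v\|^\theta
\qquad\text{for all }x,\ v,\ n .
\end{equation}
\end{prop}

\begin{proof}
Let $q_0=e^{\theta\lambda(\theta)}$, and let $(e_i)$ be the standard basis. We have $\|B\|^\theta\le\sum_i\|Be_i\|^\theta$. So by \eqref{inf} the number $\max_{x,i}N_q(x,e_i)$ tends to infinity as $q$ decreases to $q_0$. Divide $N_q$ by this number and take a pointwise limit $N$ along an ultrafilter. Each $N(x,\cdot)$ is a $\theta$-seminorm, they are not all zero, and by \eqref{resolvent}
\begin{equation}\label{eigen}
\sum_sp_s\,N(sx,A(s,x)v)=q_0N(x,v).
\end{equation}
The kernels $W_x$ of these seminorms satisfy $A(s,x)W_x\subset W_{sx}$. By transitivity they all have the same dimension, and by irreducibility they are zero.

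Apply Lemma \ref{auer} to each $N(x,\cdot)$. We obtain a conjugate $A'$ of $A$ whose products satisfy
\[
\E\|B_n'^xv\|^\theta\ge(2d)^{-1}q_0^n\|v\|^\theta .
\]
Keeping one term of \eqref{eigen}, and using $\lambda(\theta)\le1$, we also get
\[
\log\|A'(s,x)\|\le H_0:=1+\theta^{-1}\log(2d/p).
\]
The product of the determinants along a cycle of $s$ in $X$ is the same for $A'$ as for $A$, and such a cycle has length at most $M$. Hence $|\det A'(s,x)|\ge e^{-CMH_0}$. By Cramer's rule, $A'$ is $H$-bounded with $H=CMH_0$.

Now apply Lemma \ref{compress} with this $H$ and with the family $(h_x)$ that conjugates $A'$ back to $A$. Take for $B$ the matrices $A'(s,x)^{\pm1}$. The cocycle $g_{sx}A'(s,x)g_x^{-1}$ is then $b$-bounded. The conjugation costs a factor at most $(d\,e^{MdH})^{2\theta}$ in the lower bound for the moments, and $\theta MdH\le CM^2\log(2/p)$.
\end{proof}

\section{Almost invariant subspaces}\label{s-sub}

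In this section $A$ is a $b$-bounded cocycle, with $b=1+3\log d$, and $\nu$ is a finitely supported probability measure on $Z$. We say that $\nu$ is \emph{$\zeta$-stationary} if $|\nu Q(Y)-\nu(Y)|\le\zeta$ for all $Y\subset Z$.

A \emph{pair of dimension $k$} is $u=(x_u,W_u)$, with $x_u\in X$ and $W_u$ a $k$-dimensional subspace of $K^d$. Letters act on pairs as they do on $Z$. For $\tau>0$ put
\[
\Nb(u,\tau)=\{(x_u,[v]):\dist(v,W_u)\le e^{-\tau}\|v\|\}.
\]
This set is empty if $k=0$. For a family $U$ of pairs, $\Nb(U,\tau)$ denotes the union of the $\Nb(u,\tau)$.

\begin{prop}\label{extract}
Let $1\le k\le d$, $0<\eta\le1$, $0<\zeta\le p\eta^3/100$ and $\tau_-\ge1$. Let $\tau_+\ge C\tau_-/(\eta\zeta)$, with $C$ large enough. Suppose that
\begin{enumerate}
\item[(i)] $\nu$ is $\zeta$-stationary;
\item[(ii)] $\nu(\Nb(u,\tau_-))\le\zeta$ for every pair $u$ of dimension $k-1$;
\item[(iii)] $\nu(\Nb(u,\tau_+))\ge\eta$ for some pair $u$ of dimension $k$.
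\end{enumerate}
Then there are a nonempty family $U$ of at most $3/\eta$ pairs of dimension $k$, and permutations $\hat s$ of $U$ for $s\in S$, such that for all $u\in U$ and $s\in S$,
\[
x_{\hat su}=sx_u,\qquad
\sin\bigl(A(s,x_u)W_u,\,W_{\hat su}\bigr)\le e^{-\tau_+/3},\qquad
\nu(\Nb(u,\tau_+/2))\ge\eta/4 .
\]
\end{prop}

\begin{proof}
We begin with a consequence of (ii). Let $u,u'$ be pairs of dimension $k$ with $\nu(\Nb(u,\tau)\cap\Nb(u',\tau))>\zeta$. Then $x_u=x_{u'}$, and
\begin{equation}\label{close}
\sin(W_u,W_{u'})\le6(d+1)e^{\tau_--\tau},\qquad\sin(W_{u'},W_u)\le6(d+1)e^{\tau_--\tau}.
\end{equation}
Indeed, suppose that the first inequality fails, and apply Lemma \ref{hyper} to $W_u$ and $T=1-\pi_{W_{u'}}$. By \eqref{proj}, the intersection lies in $\Nb((x_u,W''),\tau_-)$, which contradicts (ii). The second inequality follows by symmetry.

\emph{Choice of a scale.} Let $F_j(\tau)$ be the supremum of $\nu(\Nb(U,\tau))$ over families of $j$ pairs of dimension $k$, with $F_0=0$. It is nonincreasing in $\tau$. Put
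\[
J=\lfloor2/\eta\rfloor+2,\qquad\Delta=\tau_-+2b+\log(20(d+1)).
\]
The sum $F_1+\dots+F_J$ takes values in $[0,J]$. The interval $[\tau_+/2,\tau_+]$ contains at least $J/\zeta$ consecutive intervals of length $\Delta$. On one of them, say $[\tau-\Delta,\tau]$, each $F_j$ with $j\le J$ varies by at most $\zeta$. From now on $F_j$ means $F_j(\tau)$, and $D_j=F_j-F_{j-1}$.

\emph{Choice of a cardinality.} We have $D_1\ge\eta$. If $D_{i+1}\ge D_i-\eta^2/8$ for all $i<J$, then $D_i\ge\eta/2$ for all $i\le J$, and so $F_J>1$, which is absurd. Let $j<J$ be the first index where this inequality fails. Then
\begin{equation}\label{gap}
j\le3/\eta,\qquad D_j\ge\eta/2,\qquad D_{j+1}<D_j-\eta^2/8 .
\end{equation}
Choose a family $U$ of $j$ pairs with $\nu(\Nb(U,\tau))\ge F_j-\zeta$. Each of its members satisfies $\nu(\Nb(u,\tau))\ge D_j-\zeta\ge\eta/4$.

\emph{Invariance.} Put $\tau'=\tau-2b$, so that $s^{-1}\Nb(U,\tau)\subset\Nb(s^{-1}U,\tau')$. By (i),
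\[
F_j-2\zeta\le\sum_sp_s\,\nu(\Nb(s^{-1}U,\tau')).
\]
Each of these measures is at most $F_j+\zeta$. Therefore, for every $s$,
\begin{equation}\label{near}
\nu(\Nb(s^{-1}U,\tau'))\ge F_j-3\zeta/p .
\end{equation}
In particular each $u'\in s^{-1}U$ satisfies $\nu(\Nb(u',\tau'))\ge D_j-4\zeta/p$.

Suppose that $\Nb(u',\tau')$ met each $\Nb(u,\tau')$, $u\in U$, in a set of measure at most $\zeta$. Adding $u'$ to $U$ would give
\[
F_{j+1}+\zeta\ge(F_j-\zeta)+(D_j-4\zeta/p)-j\zeta .
\]
This contradicts \eqref{gap}, because $(j+6)\zeta/p\le9\zeta/(p\eta)<\eta^2/8$. So there is $u\in U$ for which \eqref{close} holds, with $\tau'$ in place of $\tau$. For this $u$ we have $\Nb(u',\tau')\subset\Nb(u,\tau-\Delta)$.

Choosing such a $u$ for each $u'$ defines a map from $U\simeq s^{-1}U$ to $U$. If it were not onto, \eqref{near} would give $F_j-3\zeta/p\le F_{j-1}+\zeta$, contradicting $D_j\ge\eta/2$. So it is a bijection, and we let $\hat s$ be its inverse. By \eqref{close},
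\[
\sin\bigl(A(s,x_u)W_u,W_{\hat su}\bigr)\le e^{2b}e^{-(\tau-\Delta)}\le e^{-\tau_+/3}.\qedhere
\]
\end{proof}

\section{Uniform estimates for the Lyapunov exponent}\label{s-exp}

We first prove that $\lambda(\theta)$ is continuous at $\theta=0$, with a modulus that is uniform over all cocycles. Theorem \ref{T2} is then deduced, first for the norm and then for the spectral radius.

\subsection{The exponents near $\theta=0$}

\begin{prop}\label{main}
For every $d$ there is an integer $\kappa_d$ with the following property. Let $R\ge2$ be an integer. Every $1$-bounded cocycle of dimension $d$, with $M\le R$ and $p\ge1/R$, satisfies
\[
\lambda(R^{-\kappa_d})-\lambda(-R^{-\kappa_d})\le1/R .
\]
\end{prop}

\begin{proof}
We argue by induction on $d$. Let $\kappa$ be the largest of the $\kappa_k$ with $k<d$, and $\kappa=0$ if $d=1$. Since $R$ may be replaced by a fixed power of $R$, it is enough to prove the bound $C/R$ when $R$ is large in terms of $d$.

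\paragraph{The reducible case.}
After conjugating by matrices of bounded norm and bounded inverse, $A$ is block triangular, with $C$-bounded diagonal blocks $A_1,A_2$. Let $\theta>0$. The formula \eqref{inf} shows that $\lambda(\theta)$ is upper semicontinuous in $A$. Since the off-diagonal block can be made arbitrarily small by conjugation, $\lambda(\theta)$ is the larger of its values for $A_1$ and $A_2$. Also, $\lambda(-\theta)$ is at least its value for either block. The induction hypothesis and rescaling settle this case.

\paragraph{Parameters.}
From now on $A$ is irreducible. Put
\begin{gather*}
\eta_k=R^{-5^{d-k}}\quad(0\le k\le d),\qquad Y=1/\eta_0,\qquad\theta=Y^{-\kappa-1},\qquad\Omega=Y^4/\theta,\\
\tau_k=\Omega^{2k}\quad(0\le k\le d),\qquad m_k=\Omega^{2k-1}\quad(1\le k\le d),\qquad T=\Omega^{2d}.
\end{gather*}
We replace $A$ by the conjugate given by Proposition \ref{adapted} for this $\theta$. Fix $z_*\in Z$, and put
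\[
\beta=f_T(z_*)/T+1/R .
\]
We shall show that
\begin{equation}\label{claim}
\min\Bigl(\lambda(\theta),\ \frac1{m_d}\max_x\E\log\|B^x_{m_d}\|\Bigr)\le\beta+C/R .
\end{equation}
This is enough. Indeed, let $\theta'=1/(RT)$, which is a fixed negative power of $R$ and is smaller than $\theta$. By monotonicity and Lemma \ref{hoef}, $\lambda(\theta')$ is at most the left side of \eqref{claim} plus $C/R$. Since $z_*$ is arbitrary, we get $\lambda(\theta')\le\inf f_T/T+C/R$. By Lemma \ref{hoef} again, $\lambda(\theta')\le\lambda(-\theta')+C/R$.

\paragraph{A measure carried by slow vectors.}
Let $\nu_0=\frac1T\sum_{t<T}\delta_{z_*}Q^t$. This measure is $(1/T)$-stationary, and $\int f_1\,d\nu_0=\beta-1/R$. We use the proof of Hopf's maximal ergodic lemma. The function
\[
F=\max_{0\le m\le m_d}(f_m-m\beta)
\]
satisfies $0\le F\le Cm_d$ and $F-QF\le(f_1-\beta)\mathbf 1_{\{F>0\}}$. Integrating against $\nu_0$ gives
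\[
-Cm_d/T\le-1/R+C\,\nu_0(F=0).
\]
Since $m_d/T=1/\Omega$, it follows that $\nu_0(F=0)\ge1/(CR)$.

Let $\chi:\mathbb R\to[0,1]$ be $R$-Lipschitz, equal to $1$ on $(-\infty,\beta]$ and to $0$ on $[\beta+1/R,\infty)$. Put
\[
\psi=\prod_{k=1}^d\chi(f_{m_k}/m_k),\qquad\nu=\frac{\psi\,\nu_0}{\int\psi\,d\nu_0}.
\]
We have $\psi=1$ where $F=0$, so the denominator is at least $1/(CR)$. On the support of $\nu$,
\begin{equation}\label{slow}
f_{m_k}\le m_k(\beta+1/R)\qquad\text{for every }k .
\end{equation}

We check that $\nu$ is almost stationary. Let $z_0$ have law $\nu_0$, and let $z_1$ be the next step of the chain. For $m\le T$, \eqref{harm} gives
\[
\E|f_m(z_1)-f_m(z_0)|^2=\int f_m^2\,d(\nu_0Q-\nu_0)+2\int f_m(f_m-Qf_m)\,d\nu_0\le Cm .
\]
Hence $\E|\psi(z_1)-\psi(z_0)|\le CR/\sqrt{m_1}$. So $\nu$ is $\zeta$-stationary with
\[
\zeta\le CR\,\bigl(1/T+R/\sqrt\Omega\bigr)\le\eta_0 .
\]

\paragraph{Slow subspaces.}
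Let $k\ge1$ be the smallest integer such that $\nu(\Nb(u,\tau_k))\ge\eta_k$ for some pair $u$ of dimension $k$. It exists, because some fibre of $Z\to X$ has measure at least $1/M\ge\eta_d$. Proposition \ref{extract} applies with
\[
(\eta,\zeta,\tau_-,\tau_+)=(\eta_k,\eta_{k-1},\tau_{k-1},\tau_k).
\]
It gives a family $U$, which we replace by one orbit of the permutations $\hat s$. Then $|U|\le Y$. Write $m=m_k$. We claim that
\begin{equation}\label{slowW}
\E\log\|B_m^{x_u}|_{W_u}\|\le m(\beta+C/R)\qquad\text{for every }u\in U .
\end{equation}

Fix $u$ and a value $B$ of $B_m^{x_u}$. Let $W''$ be the hyperplane of $W_u$ that Lemma \ref{hyper} associates with $B$. We have $\|B^{\pm1}\|\le e^{bm}$ and $\tau_k/2\ge\tau_{k-1}+2bm+2$. So a unit vector $v$ in $\Nb(u,\tau_k/2)$ that is not in $\Nb((x_u,W''),\tau_{k-1})$ satisfies
\[
\|Bv\|\ge\tfrac16e^{-\tau_{k-1}}\|B|_{W_u}\| .
\]
The remaining unit vectors satisfy $\|Bv\|\ge e^{-2bm}\|B|_{W_u}\|$. By the minimality of $k$, they carry a proportion at most $4\eta_{k-1}/\eta_k\le1/R$ of the measure of $\Nb(u,\tau_k/2)$. Average $\log\|Bv\|$ over $v$ for the restriction of $\nu$ to this set, and then over $B$. Using \eqref{slow} and $\tau_{k-1}/m=1/\Omega$, we obtain \eqref{slowW}.

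If $k=d$, then $W_u=K^d$, and the points $x_u$ cover $X$ by transitivity. In this case \eqref{slowW} gives \eqref{claim}.

\paragraph{Induction.}
Suppose that $k<d$. Let $\iota_u$ and $\mathrm{pr}_u$ be the maps attached to $W_u$ in \S2.1. Define a cocycle of dimension $k$ over $U$ by
\[
\hat A(s,u)=\mathrm{pr}_{\hat su}\,A(s,x_u)\,\iota_u .
\]
By \eqref{proj} and Proposition \ref{extract},
\[
\|A(s,x_u)\iota_u-\iota_{\hat su}\hat A(s,u)\|\le Ce^{-\tau_k/3}.
\]
So $\hat A$ is invertible and $C$-bounded. After $m$ steps the error is at most $C^me^{-\tau_k/3}$, which is less than $\frac12e^{-bm}$ because $\tau_k=\Omega m$. For every word of length $m$ and every $y\in K^k$, we therefore have
\begin{equation}\label{compare}
C^{-1}\|B_m^{x_u}\iota_uy\|\le\|\hat B_m^uy\|\le C\|B_m^{x_u}\iota_uy\| .
\end{equation}

Let $\hat\lambda$ denote the exponents of $\hat A$. By \eqref{moment} and \eqref{compare},
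\[
\E\|\hat B_m^uy\|^\theta\ge e^{-CR^3}e^{m\theta\lambda(\theta)}\|y\|^\theta\qquad\text{for all }u\text{ and }y .
\]
This inequality can be iterated. Since $\theta m\ge Y^4$, it gives
\[
\hat\lambda(\theta)\ge\lambda(\theta)-1/R .
\]
Next, apply the induction hypothesis to $\hat A$ after rescaling, with $Y$ in place of $R$. Since $\theta\le Y^{-\kappa}/C$, it gives
\[
\hat\lambda(0)\ge\hat\lambda(\theta)-1/R .
\]
Finally, $m\hat\lambda(0)$ is at most the mean over $u\in U$ of $\E\log\|\hat B_m^u\|$. By \eqref{slowW} and \eqref{compare},
\[
\hat\lambda(0)\le\beta+C/R .
\]
Together these three inequalities give $\lambda(\theta)\le\beta+C/R$, which proves \eqref{claim}.
\end{proof}

\subsection{Large deviations of the norm}

We return to the setting of Theorem \ref{T2}, with $M=1$ and $L=1$, so that $\lambda(0)=\lambda_1$. Put $R=\lceil1/(\varepsilon p)\rceil$ and $\theta=R^{-\kappa_d}$. By Proposition \ref{main}, both $\lambda(\theta)$ and $\lambda(-\theta)$ are within $\varepsilon$ of $\lambda_1$.

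\paragraph{Lower tail.}
The sequence $\E\|B_n\|^{-\theta}$ is supermultiplicative. Hence it is at most $e^{-n\theta\lambda(-\theta)}$ for \emph{every} $n$. Markov's inequality gives
\[
\Prob\bigl(\log\|B_n\|\le n(\lambda_1-2\varepsilon)\bigr)\le e^{-\theta\varepsilon n}.
\]

\paragraph{Upper tail.}
Let $q=e^{\theta(\lambda_1+2\varepsilon)}$. By \eqref{resolvent}, $\E N_q(B_nv)\le q^nN_q(v)$. Lemma \ref{auer} then gives $h$ such that $\E\|hB_nh^{-1}\|^\theta\le2d^2q^n$ for all $n$.

Let $n_0=\lceil\log(2d^5)/(\theta\varepsilon)\rceil$, and apply Lemma \ref{compress} to $h$ with $H=2n_0$. Every product $B$ of length $n_0$ satisfies
\[
e^{-H}\|B\|\le e^{-n_0}\le\spr(B)\le\|hBh^{-1}\| .
\]
We thus obtain $g$ with $\|g^{\pm1}\|\le e^{Cn_0}$ and
\[
\E\|gB_{n_0}g^{-1}\|^\theta\le2d^5q^{n_0}\le e^{\theta n_0(\lambda_1+3\varepsilon)} .
\]
Cutting $B_n$ into blocks of length $n_0$ gives $\E\|B_n\|^\theta\le e^{C\theta n_0+\theta n(\lambda_1+3\varepsilon)}$. For $n\ge Cn_0/\varepsilon$ it follows that
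\[
\Prob\bigl(\log\|B_n\|\ge n(\lambda_1+5\varepsilon)\bigr)\le e^{-\theta\varepsilon n}.
\]

The numbers $1/\theta$ and $n_0$ are bounded by fixed powers of $1/(\varepsilon p)$. Moreover, the conclusion of Theorem \ref{T2} is empty when $n\le(\varepsilon p)^{-C}$ and $C\ge3$. Replacing $\varepsilon$ by $\varepsilon/5$, we have proved
\begin{equation}\label{ldt}
\Prob\bigl(\bigl|\log\|B_n\|-n\lambda_1\bigr|>\varepsilon n\bigr)\le C\exp(-(\varepsilon p)^Cn).
\end{equation}

\subsection{Large deviations of the spectral radius}

\begin{proof}[End of the proof of Theorem \ref{T2}]
We may assume that $\varepsilon n$ is large in terms of $d$. Write $B_n=G_2G_1$, where $G_1$ and $G_2$ have lengths $l_1=\lfloor n/2\rfloor$ and $l_2=n-l_1$. The product $G_1G_2$ has the same law as $B_n$.

Put $\sigma_j=\lambda_1+\dots+\lambda_j$, and apply \eqref{ldt} to all exterior powers, after rescaling. Outside an event of the required probability,
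\[
\bigl|\log\|\wedge^jG\|-l\sigma_j\bigr|\le\varepsilon n
\]
for all $j$ and for each of the matrices $G=G_1,\ G_2,\ G_2G_1,\ G_1G_2$, where $l$ is the length of $G$.

Let $j$ be the first index with $\lambda_j-\lambda_{j+1}\ge100\varepsilon$, or $j=d$ if there is none. Then $\sigma_j/j\ge\lambda_1-100d\varepsilon$. We claim that
\begin{equation}\label{trace}
|\tr\wedge^jB_n|\ge e^{n\sigma_j-5\varepsilon n}.
\end{equation}
This is clear for $j=d$. For $j<d$, \eqref{rankone} gives $\wedge^jG_i=P_i+E_i$, where $P_i$ has rank one and
\[
\|E_i\|\le Ce^{l_i\sigma_j-30\varepsilon n},\qquad\|P_i\|\le Ce^{l_i\sigma_j+\varepsilon n}.
\]
Hence $\wedge^j(G_2G_1)-P_2P_1$ and $\wedge^j(G_1G_2)-P_1P_2$ have norm at most $Ce^{n\sigma_j-29\varepsilon n}$. In particular $\|P_2P_1\|$ and $\|P_1P_2\|$ are at least $\frac12e^{n\sigma_j-\varepsilon n}$. For matrices of rank one,
\[
\|P_2P_1\|\,\|P_1P_2\|=|\tr P_2P_1|\,\|P_1\|\,\|P_2\| .
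\]
So $|\tr P_2P_1|\ge C^{-1}e^{n\sigma_j-4\varepsilon n}$, and \eqref{trace} follows.

Since $|\tr\wedge^jB_n|\le C\spr(B_n)^j$, we get $\log\spr(B_n)\ge n(\lambda_1-C\varepsilon)$. It remains to replace $\varepsilon$ by $\varepsilon/C$.
\end{proof}

\begin{coro}\label{rate}
There are $C,c>0$, depending only on $d$, such that under the hypotheses of Theorem \ref{T2},
\[
\Bigl|\tfrac1n\E\log\|B_n\|-\lambda_1\Bigr|+\Bigl|\tfrac1n\E\log\spr(B_n)-\lambda_1\Bigr|\le CL\,p^{-1}n^{-c}.
\]
\end{coro}

\begin{proof}
Both logarithms lie in $[-Ln,Ln]$. Take $\varepsilon=p^{-1}n^{-1/(2C)}$, with the constant $C$ of Theorem \ref{T2}. If $\varepsilon>1/2$ there is nothing to prove. Otherwise the exceptional event has probability at most $Ce^{-\sqrt n}$.
\end{proof}

\section{Compactification}\label{s-comp}

In this section $\Gamma$, $G$ and $\mu$ are as in the introduction, and constants may depend on them.

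\subsection{Representations and displacement}

We use the following standard fact (see \cite{Tits} and \cite[\S2]{Ben}). There are finitely many rational representations $\pi_i$ of $G$, and linear forms $\omega_i$ spanning the dual of the Cartan subspace, such that for all $g\in G$,
\begin{equation}\label{weights}
\log\spr(\pi_i(g))=\omega_i(v(g)),\qquad
\bigl|\log\|\pi_i(g)\|-\omega_i(\delta(x_0,gx_0))\bigr|\le C .
\end{equation}
For $\SL_d$ these are the exterior powers. For a reductive group one adds rational characters to the representations of Tits. By \eqref{weights}, $\Lambda(\rho)$ exists, and $\omega_i(\Lambda(\rho))$ is the top exponent of $\pi_i\circ\rho$.

We also use three results of Parreau \cite[\S\S5.5, 5.6]{Par}.
\begin{itemize}
\item The displacement $D(\rho_k)$ tends to infinity when $[\rho_k]$ leaves every compact set.
\item One has $\|v(\rho(\gamma))\|\le D(\rho)\,|\gamma|$, where $|\gamma|$ is the word length.
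\item There is a finite set $F\subset\Gamma$ such that $D(\rho)\le C\max_{\gamma\in F}\|v(\rho(\gamma))\|$ whenever $D(\rho)$ is large.
\end{itemize}
Since $w\neq0$, they show that the ratio $t_k/D(\rho_k)$ in \eqref{conv} stays between two positive constants for large $k$. In particular $(1+D(\rho_k))/t_k$ is bounded.

\subsection{Proof of Theorem \ref{T1}}

The group $G$ acts cocompactly on its symmetric space or building. After conjugating $\rho$, we may therefore assume that the displacement at $x_0$ is at most $D(\rho)+C$. Theorem \ref{T2} then applies to each $\pi_i\circ\rho$, with $L=C(1+D(\rho))$. Corollary \ref{rate} and \eqref{weights} give assertion (1), together with
\begin{equation}\label{cartan}
\Bigl\|\Lambda(\rho)-\tfrac1n\E\,\delta(x_0,\rho(\gamma_n)x_0)\Bigr\|\le C(1+D(\rho))\,n^{-c}.
\end{equation}

Now let $[\rho_k]$ tend to $[w]$, with each $\rho_k$ conjugated as above. For fixed $n$, $\Lambda_n$ is a finite average, so $\Lambda_n(v\circ\rho_k)/t_k\to\Lambda_n(w)$. By (1), there is a constant $C'$ such that
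\[
\limsup_k\|\Lambda(\rho_k)/t_k-\Lambda_n(w)\|\le C'n^{-c}\qquad\text{for every }n .
\]
Thus $\Lambda_n(w)$ is a Cauchy sequence, and $\Lambda(\rho_k)/t_k$ converges to its limit $\Lambda(w)$.

The limit action $\rho_\infty$ is the action on the asymptotic cone with base point $x_0$ and scales $t_k$. The vector-valued distance in the cone is the limit of $\delta/t_k$ \cite[\S2.3]{Par}. Dividing \eqref{cartan} by $t_k$ and passing to the limit, we find that $\frac1n\E\,\delta(x_0,\rho_\infty(\gamma_n)x_0)$ tends to $\Lambda(w)$. This proves (2).

For (3), Theorem \ref{T2} gives $c_\varepsilon>0$, independent of $k$, such that
\[
\Prob\bigl(\|v(\rho_k(\gamma_n))-n\Lambda(\rho_k)\|>\varepsilon nt_k/4\bigr)\le Ce^{-c_\varepsilon n}.
\]
Letting $k$ tend to infinity for fixed $n$, we get the same bound for the probability that $\|w(\gamma_n)-n\Lambda(w)\|>\varepsilon n/4$. It remains to choose $k_0$ so that $\|\Lambda(\rho_k)/t_k-\Lambda(w)\|\le\varepsilon/2$ for $k\ge k_0$. \qed

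\subsection{Meromorphic families}

The same argument extends the theorem of Dujardin and Favre to all dimensions, for finitely supported measures.

\begin{coro}
Let $A_s(t)\in\GL_d(\mathbb C)$, $s\in S$, be holomorphic on a punctured disc and meromorphic at $0$. Let $\lambda_k^{\mathrm{na}}$ be the Lyapunov exponents of the same matrices over $\mathbb C(\!(t)\!)$, with $|t|=e^{-1}$. Then for every $k$,
\[
\lambda_k(t)/\log|t|^{-1}\longrightarrow\lambda_k^{\mathrm{na}}\qquad\text{as }t\to0 .
\]
\end{coro}

\begin{proof}
By taking exterior powers it suffices to treat $k=1$. For fixed $n$, the quotient $\E\log\|B_n(t)\|/\log|t|^{-1}$ tends to the corresponding expectation over $\mathbb C(\!(t)\!)$. Apply Corollary \ref{rate} over $\mathbb C$, with $L=O(\log|t|^{-1})$, and let $n$ tend to infinity.
\end{proof}

\section{Moduli of continuity}\label{s-mod}

We prove Corollary \ref{C3}. Constants may now depend on $d$, $L$ and $p_0$, and in \S7.2 also on $g$. Write $a_n=\E\log\|B_n\|$. For two points of $\mathcal P$ at distance $\xi$, the products along a given word differ by at most $n\xi e^{Ln}$ and have norm at least $e^{-Ln}$. The laws of the words differ by at most $n\xi$ in total variation. Hence
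\begin{equation}\label{lip}
|a_n-a_n'|\le\xi\,e^{Cn}.
\end{equation}

\subsection{The general case}

By \eqref{lip} and Corollary \ref{rate}, $|\lambda_1-\lambda_1'|\le\xi e^{Cn}+Cn^{-c}$. Taking $n$ close to $(\log1/\xi)/(2C)$ gives assertion (1) for $\lambda_1$. The other exponents follow by taking exterior powers.

\subsection{The case of a simple top exponent}

The passage from large deviations to H\"older continuity uses the avalanche principle of Goldstein and Schlag \cite{GS}, as in \cite{DK1}. Thanks to Corollary \ref{rate}, one application of an elementary form of it is enough. We give the argument, which works over any $K$.

Suppose that $\lambda_1-\lambda_2\ge g$, and put $\varepsilon=g/100$. Let $G_1,\dots,G_N$ be consecutive blocks of length $n$, where $n$ is large and $N=\lfloor e^{c_1n}\rfloor$. Choose $c_1\le\varepsilon$ small enough. By Theorem \ref{T2}, outside an event of probability $C/N$, the logarithms of $\|G_i\|$, $\|\wedge^2G_i\|$ and $\|G_{i+1}G_i\|$ are all within $\varepsilon n$ of $n\lambda_1$, $n(\lambda_1+\lambda_2)$ and $2n\lambda_1$ respectively.

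Outside this event, \eqref{rankone} gives $G_i=P_i+E_i$, where $P_i$ has rank one and
\[
\|E_i\|\le Ce^{-97\varepsilon n}\|P_i\|,\qquad
\|P_{i+1}P_i\|\ge\tfrac12e^{-3\varepsilon n}\|P_{i+1}\|\,\|P_i\| .
\]
For matrices of rank one,
\[
\|P_N\cdots P_1\|\prod_{i=2}^{N-1}\|P_i\|=\prod_{i=1}^{N-1}\|P_{i+1}P_i\| .
\]
Expand the product $G_N\cdots G_1$. Replacing a factor $P_i$ by $E_i$ affects at most two junctions. So a term that contains $j$ factors $E_i$ has norm at most $e^{-90\varepsilon nj}\|P_N\cdots P_1\|$. Since $Ne^{-90\varepsilon n}$ is small, we obtain
\[
\log\|G_N\cdots G_1\|=\sum_{i=1}^{N-1}\log\|G_{i+1}G_i\|-\sum_{i=2}^{N-1}\log\|G_i\|+O(1).
\]
On the exceptional event the two sides differ by $O(nN)$. Taking expectations gives
\[
a_{nN}=(N-1)a_{2n}-(N-2)a_n+O(n).
\]
Divide by $nN$ and apply Corollary \ref{rate} at time $nN$. We find $c_2>0$ such that
\[
\Bigl|\lambda_1-\frac{a_{2n}-a_n}n\Bigr|\le Ce^{-c_2n}.
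\]
Together with \eqref{lip}, this gives $|\lambda_1-\lambda_1'|\le C\xi e^{Cn}+Ce^{-c_2n}$. Taking for $n$ a small multiple of $\log1/\xi$ proves assertion (2). \qed

\end{document}
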